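\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb,enumerate}
\usepackage[T1]{fontenc}
\usepackage[hidelinks]{hyperref}
\usepackage{cite}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\W}{\mathcal{W}}
\DeclareMathOperator{\cost}{cost}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Extra Dimensions Cannot Replace a Tape}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that no number of extra tape dimensions makes up for one missing head. Our main theorem says, for all $k$ and $d$, that a Turing machine with $k$ heads on $d$-dimensional storage needs $\Omega(n\log\log n)$ steps to simulate $n$ operations on $k+1$ pushdown stores on-line. This holds even if the machine is probabilistic and its heads can jump to one another, and it extends the real-time hierarchy theorem of Aanderaa (1974) to simulators of arbitrary dimension. We show that the bound is optimal for all $k,d\geq 2$ by simulating $t$ steps of any multitape machine in time $O(t\log\log t)$ with one planar tape and one linear tape. We also show that the theorem fails for tree-shaped storage: one tree tape and one linear tape simulate any number of linear tapes in linear time.
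\end{abstract}

\section{Introduction}\label{sec:intro}

This paper determines the cost of trading tapes for dimensions in on-line computation. Our main theorem is that $k$ heads cannot simulate $k+1$ ordinary tapes in linear time, however many dimensions those heads move in.

Five lines of earlier work frame the problem.
\begin{enumerate}[(i)]
\item Rabin~\cite{Rab63} proved that two linear tapes are stronger than one in real time. Aanderaa~\cite{Aan74} proved that $k+1$ are stronger than $k$.
\item Hennie and Stearns~\cite{HS66} simulated any number of linear tapes by two in time $O(n\log n)$. Paul~\cite{Pau82} proved a superlinear lower bound for the on-line simulation of $k+1$ linear tapes by $k$, which was extended in~\cite{DGPR84,PSSN90}. A recent preprint~\cite{Two26} closes the gap at $\Theta(n\log n/\log\log n)$.
\item Hennie~\cite{Hen66} proved that tapes cannot replace a dimension: no number of linear tapes can simulate a planar tape on-line in linear time.
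\item Paul, Seiferas, and Simon~\cite{PSS81} proved that each additional head saves time in every dimension $d\geq 2$. The machines that are hard to simulate in their theorem have multidimensional storage themselves.
\item Dietzfelbinger and H\"uhne~\cite{DH99} found matching bounds for simulating several linear tapes by a single head on a multidimensional tape.
\end{enumerate}

These results leave the converse of (iii) unanswered. \emph{Can dimensions replace a tape?} That is, can $k\geq 2$ heads in sufficiently many dimensions keep up with $k+1$ linear tapes? To our knowledge, it has not even been ruled out that two planar tapes simulate every multitape machine in real time. There are tasks for which the trade does work. Jiang, Seiferas, and Vit\'anyi~\cite{JSV97} exhibit a language whose real-time recognition takes three linear tapes but only two planar ones.

The difficulty is one of volume. In $L$ steps, a head on a line can reach only $O(L)$ cells, so $k$ heads have $O(L^k)$ possible placements, while $k+1$ pushdown stores can be popped to about $L^{k+1}$ combinations of depths. In the plane, $k$ heads have about $L^{2k}$ placements. There is room for a separate, precomputed arrangement of the data for every combination that might be requested.

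Section~\ref{sec:model} defines the machines, and section~\ref{sec:main} proves the main theorem, a lower bound of $\Omega(n\log\log n)$. Like the linear-tape bounds, it uses overlap~\cite{CA69,PFM74,Aan74} and incompressibility~\cite{PSS81}. Two further steps deal with the extra volume. First, we measure overlap simultaneously on cubes of all sizes, which lets us describe where two paths meet with constantly many bits per unit of overlap. Second, we show that if precomputed arrangements could serve most requests, then a small random sample of them would determine too much of the stored data. This step adapts the cell-sampling method for data structures~\cite{PTW10,Lar12} and the treatment of frequently read positions by Katz and Trevisan~\cite{KT00}.

Section~\ref{sec:upper} proves a matching upper bound. Thus the second dimension lowers the overhead of a missing tape from $\log n/\log\log n$ to $\log\log n$, and further dimensions change it by at most a constant factor. Section~\ref{sec:tree} shows that the overhead becomes constant on tree tapes, so some restriction on the geometry of the storage is necessary.

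\section{Preliminaries}\label{sec:prelim}

\paragraph{Cells and Cubes}
Logarithms are base 2. A \emph{cell} is a point of $\Z^d$. Distances are in the maximum norm, and cells at distance 1 are \emph{adjacent}. For an integer $e\geq 0$, an \emph{$e$-cube} is a set $2^ez+\{0,\ldots,2^e-1\}^d$ with $z\in\Z^d$. For $A\subseteq\Z^d$, we write $A^{(e)}$ for the set of $e$-cubes that meet $A$.

\paragraph{Kolmogorov Complexity}
We write $C(x\mid y)$ for the length of a shortest binary program that makes a fixed universal machine print $x$ when given $y$; see~\cite{LV19}. We need only two facts. For each $y$, fewer than $2^r$ strings $x$ satisfy $C(x\mid y)<r$. If a fixed algorithm recovers $x$ from $y$ and a string of length $r$, then $C(x\mid y)\leq r+O(1)$.

\section{On-Line Machines with Multidimensional Storage}\label{sec:model}

An \emph{on-line} machine receives a sequence of \emph{commands} from a finite alphabet. It sees only the current command. In any step it may emit a \emph{response}, after which the next command becomes current. Every step thus belongs to one command, and every command takes at least one step.

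\begin{definition}
A \emph{$(k,d)$-machine} is an on-line machine with a finite control and $k$ heads on a tape $\Z^d$ over a finite alphabet $\Gamma$. Initially the tape is blank and the heads are at the origin. In each step, the control sees the current command, the scanned symbols, which heads coincide, and a fresh random bit. It changes state, rewrites the scanned cells, and moves each head by a vector in $\{-1,0,1\}^d$ from its own position or from that of another head.
\end{definition}

By using tracks, such a machine can imitate, step for step, any machine that has $k$ heads in total on tapes of dimension at most $d$. We call single-head tapes of dimensions 1 and 2 \emph{linear} and \emph{planar}.

\begin{definition}
The commands for \emph{$h$ pushdown stores} are $\mathrm{push}(i,b)$ and $\mathrm{pop}(i)$, for $1\leq i\leq h$ and $b\in\{0,1\}$. The stores are initially empty. The correct response is 1 if the command pops a 1, and 0 otherwise. A machine \emph{simulates $h$ pushdown stores in time $t(n)$} if, on every sequence of $n$ commands, with probability at least $2/3$, it gives all $n$ correct responses within $t(n)$ steps.
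\end{definition}

A deterministic machine with $h$ linear tapes does this in real time.

Although many cells are within reach of a head, the cells that it actually scans lie in few cubes.

\begin{observation}\label{obs:cubes}
If $A$ is the set of cells that a $(k,d)$-machine scans in $\tau$ consecutive steps, then $|A^{(e)}|\leq k2^d(1+2\tau/2^e)$ for all $e\geq 0$.
\end{observation}
\begin{proof}
The set $A$ has at most $k\tau$ cells. Each is connected within $A$ to a starting position of a head, so $A$ has at most $k$ components. Walking around a spanning tree lists a component of $s$ cells as a sequence of at most $2s$ cells, each adjacent to the next. Cut this sequence into at most $1+2s/2^e$ pieces of length at most $2^e$. Each piece meets at most $2^d$ of the $e$-cubes.
\end{proof}

\section{A Hierarchy Across Dimensions}\label{sec:main}

We now prove our main theorem.

\begin{theorem}\label{thm:main}
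Let $k,d\geq 1$. If a $(k,d)$-machine simulates $k+1$ pushdown stores in time $t(n)$, then $t(n)=\Omega(n\log\log n)$.
\end{theorem}

Our inputs push an incompressible string and then pop it, shifting the stores against one another at random on $\Theta(\log\log n)$ scales. On one of these scales, a fast simulator must rely mostly on tape contents written before the shifts were revealed. We will use those contents to compress the string.

Fix such a machine $M$, and define the constants
\[h=k+1,\qquad c=8k(d+1)+2d+3,\qquad \gamma=2^d+\lceil\log|\Gamma|\rceil,\qquad \varepsilon=\frac{1}{200\gamma k2^d}.\]
Throughout, $n$ is sufficiently large. Let $\ell_0$ be the least power of 2 that is at least $\log^2n$, and let $\ell_j=\ell_{j-1}^{c+1}$ for $j\geq 1$. Let $m$ be the largest power of 2 with $\ell_m\leq\sqrt n$, and let $N$ be the largest multiple of $\ell_m$ that is at most $n/(2h)$. Then $m=\Theta(\log\log n)$, $2m\leq\ell_0$, and $N=\Theta(n)$. Put $T=\lfloor\varepsilon mN\rfloor$. We suppose that $t(n)\leq T$ and derive a contradiction.

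\begin{definition}\label{def:phase}
A \emph{phase of level $j$} is a sequence of commands that pops $\ell_j$ bits from each store, as follows. A phase of level 0 pops the stores one after another. For $j\geq 1$, put
\begin{equation}\label{eq:param}
\ell=\ell_{j-1},\qquad B=\ell^c,\qquad D=\frac{B}{2m},
\end{equation}
and regard the bits to be popped from each store as $B$ \emph{blocks} of length $\ell$, numbered from 0. The phase has \emph{offsets} $o_1,\ldots,o_h\in\{0,\ldots,D-1\}$ and consists of
\begin{enumerate}[(1)]
\item an \emph{opening}, which pops $o_i$ blocks from store $i$, for $i=1,\ldots,h$;
\item $B-D$ phases of level $j-1$, called its \emph{children}; and
\item a \emph{closing}, which pops $D-o_i$ blocks from store $i$, for $i=1,\ldots,h$.
\end{enumerate}
\end{definition}
Numbering the children from 0, child $q$ pops block $o_i+q$ of store $i$.

A \emph{schedule} $\omega$ is a sequence of $N/\ell_m$ phases of level $m$. In a random schedule, all offsets of all phases are independent and uniform. We identify phases across schedules by their places in the forest of phases, whose shape is fixed. The number of phases of level $j$ is
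\begin{equation}\label{eq:count}
\frac{N}{\ell_j}\Big(1-\frac1{2m}\Big)^{m-j}\in\Big[\frac{N}{2\ell_j},\frac{N}{\ell_j}\Big].
\end{equation}

For $x\in\{0,1\}^{hN}$, the input $(x,\omega)$ pushes $x$, putting $N$ bits on each store, and then follows $\omega$. It has $2hN\leq n$ commands. A run on it is \emph{successful} if all these commands are answered correctly within $T$ steps. By averaging, we can fix the random bits $\rho\in\{0,1\}^T$ so that at least $2/3$ of all pairs $(x,\omega)$ give successful runs. Then at least $1/3$ of all strings $x$ give successful runs for at least half of all schedules. Fix such a string with
\begin{equation}\label{eq:incompressible}
C(x\mid n,\rho)\geq hN-2.
\end{equation}
From now on only the schedule varies, and all runs are stopped after $T$ steps.

Let $\lambda=\lceil\log T\rceil$. For a child $u$ of a phase $v$, let $V(u)$ be the set of cells scanned during $u$, and let $V^-(u)$ be the set of cells scanned during the part of $v$ that precedes $u$. Define
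\[\cost(u)=\sum_{e=0}^{\lambda}\big|V(u)^{(e)}\cap V^-(u)^{(e)}\big|.\]
The term $e=0$ is the usual overlap. The other terms will pay for describing its location.

Given a level $j\geq 1$, use the notation~\eqref{eq:param}, call the phases of level $j$ \emph{rounds}, and call their children \emph{requests}. A request $u$ is \emph{good} if
\begin{enumerate}[(a)]
\item its commands are all answered correctly by step $T$;
\item it takes at most $\ell^2$ steps; and
\item $\gamma\cost(u)\leq\ell/4$.
\end{enumerate}
Given also a schedule $\omega$, a \emph{variant} of a round $v$ is obtained by choosing the offsets of $v$ and its descendants anew. All variants of $v$ pop the same $hB$ blocks of $x$, and their runs agree with the run on $\omega$ until $v$ begins. We call $v$ \emph{useful} if a random request in a random variant of $v$ is good with probability at least $1/8$.

A \emph{window} is an array of tape symbols indexed by $\{-\ell^2,\ldots,\ell^2\}^d$. Let $u$ be a good request in a variant of $v$. The $k$ \emph{windows of $u$} are centered at the positions of the heads when $u$ begins, but they show the tape \emph{as it was when $v$ began}. They therefore occur in the run on $\omega$, whichever variant is chosen.

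The next four lemmas are proved in Appendix~\ref{app:main}. Lemma~\ref{lem:overlap} bounds the total cost over all levels, and Lemma~\ref{lem:level} uses that bound to select a level. Lemma~\ref{lem:replay} says that the windows of a good request nearly determine its blocks. Lemma~\ref{lem:sample}, which is where the missing head matters, says that many blocks can be recovered from a sparse sample of windows.

\begin{lemma}\label{lem:overlap}
In a successful run, the costs of all phases of levels $0,\ldots,m-1$ sum to at most $5k2^dT$.
\end{lemma}

\begin{lemma}\label{lem:level}
There are a level $j\in\{1,\ldots,m\}$ and a schedule $\omega$ for which at least $1/8$ of the rounds are useful.
\end{lemma}

\begin{lemma}\label{lem:replay}
A fixed algorithm, given $n$, $\rho$, and $j$, computes the $h$ blocks popped by any good request from its $k$ windows and a self-delimiting string of at most $\ell/3$ bits.
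\end{lemma}

\begin{lemma}\label{lem:sample}
Let $A_1,\ldots,A_h$ be disjoint sets of size $B$, let $\W$ be a finite set, and let $0<p\leq1$. On a finite probability space, let $G$ be an event of probability at least $1/8$, let $W$ be a random subset of $\W$ with $|W|\leq k=h-1$, and let $a_i\in A_i$ be random elements such that
\[\Pr[a_i=a]\leq 2/B\quad\text{and}\quad\Pr[a_{i'}=a'\mid a_i=a]\leq 1/D\]
for all $i\neq i'$ and all possible values $a,a'$. Then there are an index $i$ and sets $R\subseteq A_i$ and $H\subseteq\W$ with
\[|R|\geq\frac{B}{64h}\quad\text{and}\quad|H|\leq 2^{14}h^9\,\frac BD\,p^{-2k}\]
that have the following property. Let $Z$ contain each element of $\W$ independently with probability $p$. For each $a\in R$, with probability at least $1/2$ over $Z$, some outcome in $G$ has $a_i=a$ and $W\subseteq H\cup Z$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
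Take $j$ and $\omega$ from Lemma~\ref{lem:level}. Let $\W$ be the set of windows that occur anywhere on the tape, at any time, in the run on $\omega$. A step changes at most $k$ cells, and $T\leq\ell N$, so
\[|\W|\leq 1+kT(2\ell^2+1)^d\leq N\ell^{2d+2}.\]
A window can be written with $w\leq\ell^{2d+1}$ bits. Put $p=\ell^{-4d-4}$.

For each useful round $v$, apply Lemma~\ref{lem:sample} to a random request in a random variant of $v$. Here $A_i$ is the set of locations of the $B$ blocks that $v$ pops from store $i$, and $a_i$ is the one that the request pops. The event $G$ is that the request is good, and $W$ is its set of windows if it is good and is empty otherwise. The hypotheses hold because $a_i$ is block $o_i+q$, where $q$ is uniform on $B-D\geq B/2$ values, each $o_i$ is uniform on $D$ values, and these variables are independent. We obtain sets $R_v$ and $H_v$. By the choice of $c$,
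\[|H_v|\,w\leq 2^{15}h^9m\,\ell^{8k(d+1)}\,\ell^{2d+1}\leq B.\]
By~\eqref{eq:count}, there are at most $N/(B\ell)$ rounds, so all the sets $H_v$ together occupy at most $N/\ell$ bits. There are at least $N/(16B\ell)$ useful rounds, and their sets $R_v$ are disjoint, so
\[r:=\sum_v|R_v|\geq\frac{N}{2^{10}h\ell}.\]

Now choose a single random set $Z\subseteq\W$ for all rounds, and let $\mathcal D=Z\cup\bigcup_vH_v$. Call a block \emph{recoverable} if it is popped by a good request, in some variant of its round, whose windows all lie in $\mathcal D$. Each of the $r$ blocks above is recoverable with probability at least $1/2$. Hence, with probability at least $1/3$, at least $r/4$ of them are recoverable. The expectation of $|Z|w$ is at most $N/\ell$, so $|Z|w>4N/\ell$ with probability at most $1/4$. We may therefore fix $Z$ so that $\mathcal D$ occupies at most $5N/\ell$ bits and at least $N/(2^{12}h\ell)$ blocks are recoverable.

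The blocks of every round are aligned with the partition of $x$ into $hN/\ell$ pieces of length $\ell$. To describe $x$, give $j$, $|\mathcal D|$, and $\mathcal D$, followed by an entry for each piece. An entry begins with one bit saying whether the piece is a recoverable block. If it is not, the entry lists its $\ell$ bits. If it is, the entry gives $k$ pointers into $\mathcal D$ and the string from Lemma~\ref{lem:replay}, which take $\ell/3+O(\log n)\leq\ell/2$ bits. It follows that
\[C(x\mid n,\rho)\leq hN+\frac{(h+5)N}{\ell}+O(\log n)-\frac{N}{2^{13}h}.\]
Since $\ell\geq\log^2n$, this contradicts~\eqref{eq:incompressible}. Thus $t(n)>T=\Omega(n\log\log n)$.
\end{proof}

\begin{corollary}
For each $k$, there is a language that is recognized in real time with $k+1$ pushdown stores but is not recognized in real time by a deterministic $(k,d)$-machine for any $d$.
\end{corollary}
\begin{proof}
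Take the command sequences whose last correct response is 1. A real-time recognizer decides every prefix of its input with bounded delay, so it simulates the stores in time $O(n)$.
\end{proof}

\section{Optimality of the Lower Bound}\label{sec:upper}

Two heads and two dimensions already attain the bound of Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:upper}
Every deterministic on-line machine with finitely many linear tapes can be simulated on-line by a deterministic machine with one planar tape and one linear tape, so that the first $t$ steps take time $O(t\log\log t)$.
\end{theorem}

As in the simulation of Hennie and Stearns~\cite{HS66}, we keep the data near the simulated heads in buffers of increasing size. In the plane, a buffer of $L$ symbols fits in a rectangle of side $O(\sqrt L)$. Fetching a row takes $O(\sqrt L)$ steps, and a few rows suffice for $\sqrt L$ simulated steps. Each buffer can therefore have the square of the size of the previous one. The same recurrence arises for hierarchical memory with block transfer~\cite{ACS87}. Appendix~\ref{app:upper} gives the proof.

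\begin{corollary}
For all $h>k\geq 2$ and $d\geq 2$, the optimal time for a $(k,d)$-machine to simulate $h$ pushdown stores is $\Theta(n\log\log n)$, with or without randomness.
\end{corollary}
\begin{proof}
Theorem~\ref{thm:main} gives the lower bound, and Theorem~\ref{thm:upper} gives the upper bound.
\end{proof}

\section{Linear-Time Simulation on Tree Tapes}\label{sec:tree}

A \emph{tree tape} is an infinite complete binary tree of cells, with one head that can move to the parent or to either child. The proof of Theorem~\ref{thm:main} needs the size of a window to be polynomial in its radius. On tree tapes this fails, and so does the theorem.

\begin{theorem}\label{thm:tree}
Every deterministic on-line machine with finitely many linear tapes can be simulated on-line by a deterministic machine with one tree tape and one linear tape, so that the first $t$ steps take time $O(t)$.
\end{theorem}

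The proof, in Appendix~\ref{app:tree}, uses table lookup in the manner of Hopcroft, Paul, and Valiant~\cite{HPV75}. A head descending through a table holds $\Theta(\log t)$ bits in its position, which is enough to follow all the simulated heads for $\Theta(\log t)$ steps.

\section{Conclusion}

Together with Hennie's theorem~\cite{Hen66}, our result shows that heads and dimensions are separate resources for on-line computation: neither can replace the other in linear time.

Our lower bound uses the on-line requirement, since the simulator must not learn the offsets in advance. It also needs the simulator to have strictly fewer heads than the simulated machine. In particular, it does not answer a related question of Jiang, Seiferas, and Vit\'anyi~\cite{JSV97}: can two or three multidimensional single-head tapes simulate, in real time, two heads that share a one-dimensional tape?

\appendix
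\section{Appendix: Proofs from Section~\ref{sec:main}}\label{app:main}

For a finite set $A$ of cells, let $\Phi(A)=\sum_{e=0}^\lambda|A^{(e)}|$.

\begin{proof}[Proof of Lemma~\ref{lem:overlap}]
For an interval $I$ of steps, write $\Phi(I)$ for the value of $\Phi$ on the set of cells scanned during $I$. If $I$ has $\tau\geq\ell_0\geq\lambda+1$ steps, then Observation~\ref{obs:cubes} gives
\begin{equation}\label{eq:phi}
\Phi(I)\leq k2^d(\lambda+1+4\tau)\leq 5k2^d\tau.
\end{equation}
For all finite sets $A$ and $A'$,
\[\Phi(A\cup A')=\Phi(A)+\Phi(A')-\sum_{e=0}^\lambda\big|A^{(e)}\cap A'^{(e)}\big|.\]
Let $v$ be a phase of positive level. Its \emph{parts} are its opening, its children, and its closing. Adding these one at a time and applying the identity gives
\[\sum_{u\text{ child of }v}\cost(u)\leq\sum_{I\text{ part of }v}\Phi(I)-\Phi(v).\]
Sum this over all $v$. On the right, the terms for phases of levels $1,\ldots,m-1$ cancel, and those for level $m$ are negative. The remaining terms come from openings, closings, and phases of level 0. These intervals are disjoint, and each is empty or contains at least $\ell_0$ commands. By~\eqref{eq:phi}, they contribute at most $5k2^dT$.
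\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:level}]
Choose a random schedule. Let $X_j$ be the total cost of the phases of level $j-1$ if the run is successful, and let $X_j=0$ otherwise. By Lemma~\ref{lem:overlap}, some $j\in\{1,\ldots,m\}$ has
\[\mathbb E[X_j]\leq 5k2^dT/m\leq 5k2^d\varepsilon N.\]
Fix this $j$. By~\eqref{eq:count}, the number $P$ of requests is at least $N/(2\ell)$.

In a successful run, every request satisfies (a), at most $T/\ell^2\leq\varepsilon N/\ell\leq2\varepsilon P$ requests violate (b), and at most $4\gamma X_j/\ell$ violate (c). The run is successful with probability at least $1/2$, so the expected number of good requests is at least
\[\frac P2-2\varepsilon P-40\gamma k2^d\varepsilon P\geq\frac P4.\]

Let $g_v(\omega)$ be the probability that a random request in a random variant of round $v$ of $\omega$ is good. Resampling some offsets of a random schedule gives a random schedule, and all rounds have equally many requests. Hence the average of $g_v(\omega)$ over $v$ and $\omega$ is at least $1/4$. Fix $\omega$ for which the average over $v$ is at least $1/4$. Since $g_v\leq1$, at least $1/8$ of the rounds have $g_v(\omega)\geq1/8$.
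\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:replay}]
Let $u$ be a good request in a variant of $v$, and let $Q=V(u)\cap V^-(u)$. Every cube that meets $Q$ meets both of these sets, so $\Phi(Q)\leq\cost(u)$. The string has three parts.

The first part gives the step number, state, and head positions when $u$ begins. This takes $O(\log n)=o(\ell)$ bits.

The second part gives the offsets of $u$ and its descendants, which determine the commands of $u$. This takes at most
\[\sum_{i=1}^{j-1}\frac{\ell}{\ell_i}\,h\log\ell_i=o(\ell)\]
bits. The lengths of these two parts can be fixed as functions of $n$ and $j$.

The third part gives $Q$ and the symbols in its cells when $u$ begins. Since $Q\subseteq[-T,T]^d$, we can specify $Q^{(\lambda)}$ with $3^d$ bits. For $e=\lambda,\ldots,1$ and each cube in $Q^{(e)}$, we use $2^d$ bits to say which of its subcubes belong to $Q^{(e-1)}$. We then list the symbols. This part is self-delimiting, and by (c) its length is at most
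\[3^d+\gamma\Phi(Q)\leq 3^d+\ell/4.\]
The total is at most $\ell/3$ for large $n$.

The algorithm now runs $M$ on the commands of $u$, taking the random bits from $\rho$. It needs the contents of each cell at the first time that the cell is scanned during $u$. For a cell in $Q$, these are in the string. Any other scanned cell lies outside $V^-(u)$ and so has not changed since $v$ began. By (b), it is within distance $\ell^2$ of a starting position of a head, so its contents appear in that head's window. The algorithm thus reproduces the responses of $M$, which by (a) are the bits of the $h$ blocks.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sample}]
Discard outcomes and values of probability 0, and put
\[\theta=\frac{p^k}{32hk}\quad\text{and}\quad s=\frac{\theta D}{16kh^2}.\]
Call $z\in\W$ \emph{frequent for} $a\in A_i$ if $\Pr[z\in W\mid a_i=a]\geq\theta$. Since $|W|\leq k$, at most $k/\theta$ elements are frequent for any one $a$. Let $H$ consist of the elements of $\W$ that are frequent for more than $s$ members of $A_1\cup\cdots\cup A_h$. Counting pairs gives
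\[|H|\leq\frac{hBk}{\theta s}=2^{14}k^4h^5\,\frac BD\,p^{-2k},\]
which is within the stated bound.

Fix $i\neq i'$. Given $a_i$, at most $(k/\theta)s=D/(16h^2)$ members of $A_{i'}$ share with $a_i$ a frequent element outside $H$. The probability that $a_{i'}$ is one of them is at most $1/(16h^2)$. By a union bound, with probability at least $1/8-1/16$, the event $G$ holds and each element of $W\setminus H$ is frequent for at most one of $a_1,\ldots,a_h$. In that case, since $|W|<h$, there is an $i$ for which the event
\[G_i:\quad G\text{ holds, and no element of }W\setminus H\text{ is frequent for }a_i\]
occurs. Fix an $i$ with $\Pr[G_i]\geq1/(16h)$, and let
\[R=\Big\{a\in A_i\;\Big|\;\Pr[G_i\mid a_i=a]\geq\frac1{32h}\Big\}.\]
Then $\Pr[a_i\in R]\geq1/(32h)$, so $|R|\geq B/(64h)$.

Let $a\in R$. We choose a sequence of outcomes in $G_i$, all with $a_i=a$, whose sets $W\setminus H$ are pairwise disjoint. (An outcome may be repeated if this set is empty.) Suppose that fewer than $p^{-k}$ have been chosen. Their sets $W\setminus H$ contain fewer than $kp^{-k}$ elements in all, and none of these is frequent for $a$. Given $a_i=a$, the probability that $W$ contains one of them is therefore less than $kp^{-k}\theta=1/(32h)$. Since $a\in R$, another outcome can be chosen.

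We obtain at least $p^{-k}$ outcomes. For each, the event $W\setminus H\subseteq Z$ has probability at least $p^k$, and these events are independent. The probability that none occurs is at most $(1-p^k)^{p^{-k}}<1/2$.
\end{proof}

\section{Appendix: Proof of Theorem~\ref{thm:upper}}\label{app:upper}

\begin{proof}
Give both tapes of the simulator one track for each simulated tape, and further tracks for markers. Keep the simulated state in the finite control. An \emph{$e$-segment} holds, on each track, $3\cdot2^e$ consecutive cells of the corresponding tape, with the scanned cell marked. It is \emph{centered} if every mark lies in the middle third. No head leaves a centered $e$-segment within $2^e$ steps.

We define a procedure $\mathrm{Run}(e)$ that starts with a centered $e$-segment on the linear tape, simulates $2^e$ steps, and leaves the updated segment there. For $e\leq2$, it works in the finite control, consulting commands and emitting responses just as the simulated machine does. For $e\geq3$, let $f=\lceil e/2\rceil$. The \emph{frame} of $e$ is the rectangle of the planar tape with columns $2^f,\ldots,2^{f+1}-1$ and rows $1,\ldots,3\cdot2^{e-f}$. It lies within distance $O(2^f)$ of the origin. The procedure is as follows.
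\begin{enumerate}[(1)]
\item Move the segment into the frame, row by row.
\item Repeat the following $2^{e-f}$ times. On each track, copy the row containing the mark and its two neighboring rows to the linear tape. Call $\mathrm{Run}(f)$. Copy the updated rows back.
\item Move the contents of the frame to the linear tape.
\end{enumerate}
When an iteration of (2) begins, at most $2^e-2^f$ steps have been simulated in this call. No mark is then in the first or last row, so the three rows exist and form a centered $f$-segment.

The values of $f$ decrease strictly along the recursion, so its frames are disjoint. Assume that their boundaries have been drawn, with a marker in row 0 below the first column of each. In that column, keep a marker at the current row for each track, and a token that counts the iterations by moving through the lowest third of the frame. To make a call, the planar head follows row 0 to the next frame on the left; to return, it follows row 0 to the right. Since the procedure has only one call site, no other record of the recursion is needed. Each iteration thus takes $O(2^f)$ steps apart from its call, and (1) and (3) take $O(2^e)$ steps. The running time $\tau(e)$ satisfies
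\[\frac{\tau(e)}{2^e}\leq\frac{\tau(\lceil e/2\rceil)}{2^{\lceil e/2\rceil}}+O(1),\]
so $\tau(e)=O(2^e\log(e+2))$.

The simulator calls $\mathrm{Run}(0),\mathrm{Run}(1),\ldots$ in turn. Before the top-level call $\mathrm{Run}(e)$, it has simulated $2^e-1$ steps, so every nonblank cell of a simulated tape is within distance $2^e-1$ of its head. By shifting and padding each track of the previous segment, with the planar tape as scratch space, it forms a centered $e$-segment containing all nonblank cells in time $O(2^e)$. It erases the old frames in the same time. The new frames have total perimeter $O(2^{e/2})$, so it can draw them with binary counters in time $2^{e/2}e^{O(1)}=O(2^e)$.

Step $t$ is simulated during the top-level call with $e=\lfloor\log t\rfloor$. The total time through the end of that call is $O(t\log\log t)$.
\end{proof}

\section{Appendix: Proof of Theorem~\ref{thm:tree}}\label{app:tree}

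\begin{proof}
The simulator works in epochs $e=1,2,\ldots$. Let $b=\max\{1,\lfloor\alpha e\rfloor\}$, where $0<\alpha\leq1$ is a small rational constant depending on the simulated machine. Epoch $e$ simulates $\lceil2^e/b\rceil$ batches of $b$ steps, and by its end $O(2^e)$ steps have been simulated in all.

The left subtree stores the simulated tapes, cut into blocks of $b$ cells. Each block has an address of a fixed length $O(e)$, consisting of its tape number and block number in binary. It is written on a path below the node with that address. The linear tape holds the addresses of the scanned blocks. Fetching a block, replacing it, or changing a block number by one takes $O(e)$ steps.

The right subtree stores a table. Encode by a binary string $\sigma$ of a fixed length $O(b)$ the simulated state together with three consecutive blocks of each tape, the scanned cell being marked in the middle one. Let $y$ encode, with a fixed number of bits per command, a sequence of $i\leq b$ commands, to be understood as the commands current in the next $i$ steps. The node with address $\sigma y$ records the response, if any, emitted in the last of these steps. If $i=b$, a path below it records the resulting state, blocks, and marks. The table has $2^{O(b)}$ entries, each computable by direct simulation in time polynomial in $b$. For small enough $\alpha$, it can be built in time $O(2^e)$.

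To simulate a batch, fetch the relevant blocks and assemble $\sigma$ on the linear tape. Descend to the node $\sigma$ of the table. Then, $b$ times, descend along the code of the current command and emit the response recorded there, if any. Finally, copy the result to the linear tape, write the blocks back, and update the addresses. This takes $O(e)=O(b)$ steps, and no command is consulted before it is current.

At the start of an epoch, copy the stored blocks in order to the linear tape, erase the tree, store the tapes with the new block length, and build the new table. There are $O(2^e/b)$ blocks, so this takes $O(2^e)$ steps. Each epoch therefore takes time $O(2^e)$ and simulates at least $2^e$ steps. Step $t$ falls in an epoch with $2^e=O(t)$, and the total time through that epoch is $O(t)$.
\end{proof}

\end{document}
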